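\documentclass{amsart}
\usepackage{amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\title{The Lowest Sheet of an Embedded Minimal Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
If an embedded minimal surface in the unit ball of $\R^3$ lies above a plane through the center and comes within $\epsilon$ of the center, then its lowest sheet is a graph away from holes of diameter $O(\epsilon)$. No bound on genus or area is needed, and for a disk there are no holes. The same is true for the critical points of every smooth elliptic integrand, and for non-variational equations of the same type.
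\end{abstract}
\maketitle

\section{Introduction}
This paper proves a one-sided regularity theorem for embedded minimal surfaces of arbitrary topology. Suppose such a surface lies above a plane and comes close to it at one point. Then, seen from below, it is a nearly flat graph with small holes. In particular, its lowest sheet closes up around the holes and does not spiral.

\begin{thm}\label{Main}
There are $C,\tau_0>0$, depending only on $a$, with the following property. Let $\Sigma\in\mathcal E_a(B_1)$ lie in $\{x_3>0\}$ and meet $B_\epsilon$, and let $0<\tau\le\tau_0$. Then there are a $\tau$-Lipschitz function $W\ge0$ on $\R^2$ and a compact set $K\subset\overline D_{1/4}$ such that:
\begin{enumerate}
\item $W(0)\le2\epsilon$, and no point of $\Sigma$ lies below the graph of $W$;
\item on $D_{1/4}\setminus K$ the function $W$ is smooth, $|\nabla W|<\tau$, and the graph of $W$ is an open subset of $\Sigma$;
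\item every connected component of $K$ has diameter at most $C\epsilon/\tau$.
\end{enumerate}
\end{thm}

Here $B_r\subset\R^3$ and $D_r\subset\R^2$ are open balls. The coefficient $a$ assigns smoothly to each $\nu\in S^2$ a positive definite symmetric endomorphism of $\nu^\perp$. An oriented surface with unit normal $\n$ is \emph{$a$-minimal} if
\begin{equation}\label{Eq}
\tr\big(a(\n)\circ d\n\big)=0 .
\end{equation}
We write $\mathcal E_a(B)$ for the connected $a$-minimal surfaces that are properly embedded in the open set $B$. Minimal surfaces correspond to $a=\mathrm{Id}$. The critical points of a smooth elliptic integral $\int F(\n)$, with $F$ positively one-homogeneous, correspond to $a=D^2F$, and we call them \emph{$F$-minimal}. In general $a$ need not be variational, even, or close to the identity.

The bound in (3) is sharp. A catenoid with neck radius $\epsilon$ and vertical axis at distance $1/8$ from the origin can be placed so that it lies above the plane in $B_1$ and passes within $3\epsilon$ of the origin. Its slope exceeds $\tau$ on a region of diameter comparable to $\epsilon/\tau$.

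Whether there are any holes is decided by a single closed curve.

\begin{thm}\label{Sheet}
There are $\epsilon_0,C>0$, depending only on $a$, with the following property. Let $\Sigma$ be as in Theorem \ref{Main}, with $\epsilon\le\epsilon_0$ and $\tau=\tau_0$. Then $\Sigma$ contains the graph $\tilde c$ of $W$ over a smooth Jordan curve $c\subset D_{1/4}\setminus K$ that surrounds $\overline D_{1/8}$. Suppose that either
\begin{enumerate}
\item $\tilde c$ bounds a disk in $\Sigma$, as it does when $\Sigma$ is simply connected; or
\item $\Sigma$ is $F$-minimal and $\tilde c$ has zero vertical flux.
\end{enumerate}
Then $\Sigma$ contains the graph of a function $u$ on $D_{1/8}$, no point of $\Sigma$ lies below this graph, and
\[
u+|\nabla u|+|D^2u|\le C\epsilon\quad\text{on }D_{1/10}.
\]
\end{thm}

The model for these statements is the one-sided curvature estimate of Colding and Minicozzi \cite{CM4}. It says that an embedded minimal disk on one side of a plane is graphical wherever it is close to the plane. That estimate is the basic tool in the proofs of the uniqueness of the helicoid by Meeks and Rosenberg \cite{MR} and by Bernstein and Breiner \cite{BB}. Meeks and Tinaglia \cite{MT} extended it to disks of constant mean curvature. The earlier estimates of Schoen and Simon \cite{SS} and the compactness theorems of White \cite{Wh} allow anisotropic equations, but need control of area and topology. Without topological hypotheses, Colding and Minicozzi \cite{CMc} have obtained one-sided volume bounds. To our knowledge Theorem \ref{Main} is new even for minimal surfaces.

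The proof in \cite{CM4} rests on the theory of multivalued graphs in disks, and so on curvature estimates for stable surfaces. For anisotropic integrands the corresponding Bernstein theorem is obtained under a restriction on the ellipticity; see De Rosa, Halavati and Wang \cite{DHW}. For a general $a$ there is no functional to minimize at all. Our argument uses neither stability nor monotonicity. It gives the following half-space theorem for cones.

\begin{thm}\label{Cone}
There is $\delta>0$, depending only on $a$, with the following property. Let $\Sigma\in\mathcal E_a(\R^3)$ be disjoint from $\{x_3\le-\delta\sqrt{x_1^2+x_2^2}\}$. If $\Sigma$ is simply connected, or if $\Sigma$ is $F$-minimal with finite genus and one end, then $\Sigma$ is a plane.
\end{thm}

For minimal surfaces, Theorem \ref{Sheet}(1) is contained in \cite{CM4}, and Theorem \ref{Cone} follows from \cite{MR,BB2}.

\begin{rem}
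In one respect our results fall short of \cite{CM4}, which controls every sheet near the plane and not only the lowest. Theorem \ref{Sheet} can be applied to successive sheets, but the radius shrinks each time. We do not prove a uniform estimate for all sheets, or the uniqueness of the helicoid, for general $a$.
\end{rem}

We take $W$ to be the largest $\tau$-Lipschitz function whose graph lies below $\Sigma$. Whatever the topology of $\Sigma$, this is a supersolution of an equation in divergence form, and its Riesz measure has mass $O(\epsilon)$. By embeddedness, the graph of $W$ is a smooth piece of $\Sigma$ except on a set $K$ where $W$ has slope $\tau$. So we must show that a supersolution with small mass cannot be steep along a long continuum.

A covering argument does not suffice for this. Already for the Laplacian, the steep set need not be covered by disks whose radii have a small sum \cite{AE}. In that case the statement follows from Jones' theorem that a continuum carries a substantial positive measure with bounded Cauchy transform; see \cite{Pa,To}. Sections \ref{LipSec} and \ref{SteepSec} prove a nonlinear version. We first treat Lipschitz graphs, by testing the equation with a bounded Cauchy transform. The nonlinear error is handled by a form of Dahlberg's bilinear estimate \cite{Da}. A stopping time argument then reduces a general continuum to a Lipschitz graph. It combines the rising sun idea of David \cite{Dv} with comparison estimates of the kind used by Duzaar and Mingione \cite{DM}. Treating a minimal surface through touching from one side is in the spirit of Savin \cite{Sa}.

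\section{Geometric Structure of the Lower Envelope}
The standard analytic results that we use are collected in Appendix \ref{App}. Unless stated otherwise, the constants $C,c>0$ depend only on $a$.

\subsection{Preliminaries}
We write $y=(y',y_3)\in\R^2\times\R$. The \emph{slope} of $\Sigma$ at $y$ is the slope, possibly infinite, of its tangent plane. Equation \eqref{Eq} is invariant under translations and dilations. For a graph with a given orientation it reads $a^{ij}(\nabla u)u_{ij}=0$, where $(a^{ij})$ is smooth, symmetric and positive definite.

\begin{lem}\label{DivLem}
There is $\tau_0\in(0,1/10]$ such that, for either orientation, $a$-minimal graphs with $|\nabla u|\le2\tau_0$ satisfy $\Div\A(\nabla u)=0$, where
\[
\A(p)=Pp+G(p).
\]
Here $P$ is symmetric and positive definite, $G\in C_c^\infty(\R^2;\R^2)$, $G(0)=0$, $DG(0)=0$, and $|DG|\le\frac12\lambda_{\min}(P)$.
\end{lem}
\begin{proof}
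On a sufficiently small disk about $p=0$, solve the linear elliptic equation
\[
\partial_2^2(fa^{11})-2\partial_1\partial_2(fa^{12})+\partial_1^2(fa^{22})=0
\]
with boundary values $1$. The solution $f$ is smooth and positive. This equation is Saint-Venant's condition, so $(fa^{ij})$ is the symmetric part of $D\A$ for some vector field $\A$. Hence $\Div\A(\nabla u)=f\,a^{ij}u_{ij}$. After subtracting an infinitesimal rigid motion, $\A(0)=0$ and $P=D\A(0)$ is symmetric. Now cut off $\A(p)-Pp$ outside a small disk.
\end{proof}

If $a=D^2F$, we take $\A$ to agree near $0$, up to an additive constant, with the gradient of $p\mapsto F(\mp p,\pm1)$.

A Lipschitz function $W$ is a \emph{supersolution} if the distribution
\[
\mu=-\Div\A(\nabla W)
\]
is a nonnegative measure. We measure steepness by
\[
\omega(x,r)=\frac1r\fint_{D_r(x)}\Big(W-\inf_{D_r(x)}W\Big).
\]
This quantity increases by at most a bounded factor when the disk is replaced by a smaller disk, or ellipse, of comparable size contained in it.

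\subsection{The Envelope}
Let $\Sigma$, $\epsilon$ and $\tau$ be as in Theorem \ref{Main}. If $\epsilon>\tau/100$, the theorem holds with $W=0$ and $K=\overline D_{1/4}$. So assume $\epsilon\le\tau/100$, and define
\begin{equation}\label{Env}
W(x)=\inf_{y\in\Sigma}\big(y_3+\tau|x-y'|\big).
\end{equation}
Then $W$ is $\tau$-Lipschitz, $0\le W(x)\le2\epsilon+\tau|x|$, and Theorem \ref{Main}(1) holds. For $|x|\le1/3$, the upper bound on $W$ confines minimizing sequences to $\overline B_{3/4}$. By properness, the infimum is then attained.

A minimizer $y$ satisfies $z_3\ge y_3-\tau|z'-y'|$ for all $z\in\Sigma$, so the slope at $y$ is at most $\tau$. If $y'\ne x$, the first order condition shows that the slope is exactly $\tau$. Define the compact set
\[
K=\{x\in\overline D_{1/4}:\text{some minimizer in \eqref{Env} has slope }\tau\}.
\]

\begin{lem}\label{EnvLem}
For one of the two fields $\A$ of Lemma \ref{DivLem}, $W$ is a supersolution on $D_{1/3}$. Theorem \ref{Main}(2) holds, and
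\begin{equation}\label{Steep}
\liminf_{s\to0}\omega(x,s)\ge\tau/8\qquad\text{for all }x\in K.
\end{equation}
\end{lem}
\begin{proof}
The connected surface $\Sigma$ divides $B_1$ into two components, and $\n$ always points into the same one. The vertical segment from a minimizer down to $\{x_3=0\}$ meets $\Sigma$ only at the minimizer. Hence $\n\cdot e_3$ has the same sign at all minimizers. This sign determines $\A$.

By compactness there is $\eta>0$, depending on $\Sigma$ and $\tau$, such that every minimizer $y$ lies on a graph $u_y$ in $\Sigma$ over $D_\eta(y')$ with $|\nabla u_y|\le2\tau$. If $y$ is a minimizer for $x$, put
\[
w_x(z)=u_y(z-x+y')+\tau|x-y'|,\qquad z\in D_\eta(x).
\]
This is a solution, $w_x\ge W$, and $w_x(x)=W(x)$. So $W$ is locally the infimum of an equi-Lipschitz family of solutions. By Lemma \ref{InfLem} it is a supersolution.

If $x\in D_{1/4}\setminus K$, the only minimizer is $y=(x,W(x))$, and its slope is less than $\tau$. Thus the graph of $W$ over $D_{1/4}\setminus K$ lies in $\Sigma$. As $\Sigma$ is embedded and $W$ is continuous, $W=u_y$ near $x$. This proves (2).

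If $x\in K$, we can choose $y$ so that $|\nabla w_x(x)|=\tau$. Then $\inf_{D_s(x)}W\le W(x)-\tau s+o(s)$. Since $W\ge W(x)-\tau s/2$ on $D_{s/2}(x)$, we obtain \eqref{Steep}.
\end{proof}

\section{Supersolutions Along Lipschitz Graphs}\label{LipSec}
In this section and the next, $W$ is any supersolution, and the closed disks considered lie in its domain.

\subsection{Approximation by Planes}
Set
\[
m(x,r)=\frac{\mu(D_r(x))}r,\qquad
\beta(x,r)=\min_\ell\frac1r\fint_{D_r(x)}(W-\ell),
\]
where $\ell$ runs over the affine functions with $\ell\le W$ on $D_r(x)$. Fix a minimizer $\ell_{x,r}$ and let $p(x,r)=\nabla\ell_{x,r}$. Clearly
\begin{equation}\label{Om}
\beta\le\omega\le\beta+|p|.
\end{equation}
The \emph{replacement} of $W$ on a disk is the solution with the same boundary values.

\begin{lem}\label{DecLem}
Let $v$ be the replacement of $W$ on $D=D_r(x)$. Then $v\le W$ and
\begin{equation}\label{Comp}
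\frac1r\fint_D(W-v)+\fint_D|\nabla(W-v)|\le Cm(x,r),\qquad m(x,r/2)\le C\beta(x,r).
\end{equation}
There is $\theta\in(0,1/4)$ such that, whenever $\beta(x,r)\le1$,
\begin{gather}
\beta(x,\theta r)\le\tfrac12\beta(x,r)+Cm(x,r),\label{Dec}\\
|p(x,\theta r)-p(x,r)|+r^{-1}|\ell_{x,\theta r}(x)-\ell_{x,r}(x)|\le C\big(\beta(x,r)+\beta(x,\theta r)\big).\label{Drift}
\end{gather}
\end{lem}
\begin{proof}
By comparison, $\ell_{x,r}\le v\le W$. The function $W-v\in H^1_0(D)$ solves $-\Div(b\nabla(W-v))=\mu$, where $b$ is an average of $D\A$. So \eqref{Comp} follows from Theorem \ref{Lin}.

Write $\beta=\beta(x,r)$. Theorem \ref{Reg} gives $r|D^2v|\le C\beta$ on $D_{r/2}(x)$. The tangent plane of $v$ at $x$, lowered by $C\beta\theta^2r$, therefore lies below $W$ on $D_{\theta r}(x)$. With \eqref{Comp} this gives
\[
\beta(x,\theta r)\le C\theta\beta+C\theta^{-3}m(x,r).
\]
Fix $\theta$ so that $C\theta\le1/2$. Finally, \eqref{Drift} holds because both affine functions approximate $W$ in $L^1(D_{\theta r}(x))$.
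\end{proof}

\subsection{Two Weighted Estimates}
Let $\gamma:\R\to\R$ be $M$-Lipschitz, with $\gamma'=0$ outside $[-1,1]$. Let $\Gamma$ be its graph, $d$ the distance to $\Gamma$, and $\Omega$ the region above $\Gamma$. The region below is treated in the same way. For the rest of this section, constants may depend on $M$.

Let $\eta_s$ be a standard mollifier on $\R$, and set
\[
g(t,s)=s+(\eta_{cs}*\gamma)(t),\qquad\Phi(t,s)=(t,g(t,s)).
\]
For $c$ small we have $1/2\le g_s\le2$. Then $\Phi$ is a bi-Lipschitz diffeomorphism from $\{s>0\}$ onto $\Omega$, and $d\circ\Phi$ is comparable to $s$. We use $(t,s)$ as coordinates on $\Omega$, and write $\Omega_\sigma=\{s>\sigma\}$.

For $\varphi\in C_c^\infty(\R)$, let $b^\varphi(t,s)=\int\varphi(\xi)\gamma'(t-cs\xi)\,d\xi$. This function is bounded, and Plancherel's theorem gives
\begin{equation}\label{Planch}
\iint|\nabla b^\varphi|^2\,s\,dt\,ds\le C_\varphi\|\gamma'\|_{L^2}^2 .
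\end{equation}
Both $g_t$ and $g_s-1$ have this form, and $\partial_sb^\varphi=\partial_tb^{-c\xi\varphi}$. Hence \emph{every second derivative of $g$ has the form $\partial_tb^\varphi$}.

\begin{lem}\label{Bil}
Let $b$ and $B$ be smooth on $\{s>0\}$, with $B$ of bounded support. Let $\sigma>0$ and $\rho=(s-\sigma)_+$. Then
\[
\Big|\iint_{s>\sigma}b_tB\,dt\,ds\Big|\le\Big(\iint_{\spt B}|\nabla b|^2\rho\Big)^{1/2}\Big(\iint|\nabla B|^2\rho\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
Integrate by parts in $s$ and then in $t$. This shows that the integral on the left equals $\iint\rho\,(b_sB_t-b_tB_s)\,dt\,ds$.
\end{proof}

\begin{lem}\label{Carl}
Let $U$ be smooth on $\Omega\cap D_{2/5}$. Suppose that there
\[
|\nabla U|\le C_0,\qquad|D^2U|^2\le-C_0\det D^2U+f^2,\qquad\int f^2d\le C_0 .
\]
Then $\int_{\Omega\cap D_{1/3}}|D^2U|^2d\le C(C_0,M)$.
\end{lem}
\begin{proof}
Take $\chi\in C_c^\infty(D_{2/5})$ equal to $1$ on $D_{1/3}$. With $\rho$ as above, the quantity $X^2=\int\chi^2\rho|D^2U|^2$ is finite. The bounded tensor $T_{ij}=U_iU_j-\delta_{ij}|\nabla U|^2$ satisfies $\partial_i\partial_jT_{ij}=2\det D^2U$. We integrate by parts twice on $\Omega_\sigma$. Since $\rho$ is Lipschitz and vanishes on $\partial\Omega_\sigma$,
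\[
2\int_{\Omega_\sigma}\chi^2\rho\det D^2U=\int_{\Omega_\sigma}\chi^2T_{ij}\,\partial_i\partial_j\rho+O(1).
\]
In the coordinates $(t,s)$, the last integral is a finite sum of terms $\iint\partial_tb^\varphi\,B$. Here $B=\chi^2T_{ij}\Psi(\nabla g)$, with $\Psi$ smooth on the range of $\nabla g$. By \eqref{Planch}, $\iint|\nabla B|^2\rho\le C(1+X^2)$. Lemma \ref{Bil} and the hypotheses now give $X^2\le C(1+X)$. So $X\le C$, and we let $\sigma\to0$.
\end{proof}

\subsection{The Tangential Derivative}
We next show that a small supersolution of a nearly linear equation has little variation along segments of $\Gamma$.

\begin{prop}\label{LipProp}
Let $\A(p)=p+G(p)$, where $G(0)=0$, $|DG|\le1/2$, $|D^kG|\le c_k$ for $k\ge2$, and
\[
|DG(p)|\le\kappa(1+|p|).
\]
Let $V\ge0$ be a $1$-Lipschitz supersolution on $D_{3/4}$ with $\int V\le\delta$. Let $S\subset\Gamma\cap D_{1/4}$ be a finite union of segments parallel to a unit vector $e$. Then
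\[
\int_S\partial_eV\,d\mathcal H^1\le C(\delta+\kappa)^{1/2},
\]
where $C$ depends only on $M$ and the $c_k$.
\end{prop}
\begin{proof}
As $\mathcal H^1(S)\le C$, we may assume that $\delta$ and $\kappa$ are small. Let $\mu$ be the measure of $V$. For $x\in\overline D_{1/2}$ we have $\beta(x,1/5)\le C\delta$, and hence $m(x,1/10)\le C\delta$. Applying \eqref{Comp} and Theorem \ref{Reg} on $D_{1/10}(x)$, we get
\begin{equation}\label{Small}
\mu(D_{1/2})+\int_{D_{1/2}}\big(V+|\nabla V|\big)\le C\delta .
\end{equation}

\emph{Step 1: smoothing $V$ off $\Gamma$.} Take a Whitney cover of $D_{2/5}\setminus\Gamma$ by disks $Q$, whose radii $r_Q$ are a small fixed multiple of the distance from their centers to $\Gamma$. We arrange that the disks $100Q$ lie in $D_{1/2}\setminus\Gamma$ and have bounded overlap. Let $\phi_Q$ be a subordinate partition of unity with $|D^k\phi_Q|\le Cr_Q^{-k}$ for $k\le 2$. Let $v_Q$ be the replacement of $V$ on $10Q$, and put
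\[
U=\sum_Q\phi_Qv_Q,\qquad m_Q=\mu(100Q)/r_Q .
\]
Since $V$ is $1$-Lipschitz, \eqref{Comp} gives $m_Q\le C$. By \eqref{Small}, $\sum m_Qr_Q\le C\delta$.

By the maximum principle and Theorem \ref{Reg}, $r_Q^{k-1}|D^kv_Q|\le C$ on $5Q$ for $1\le k\le3$. Suppose $Q'$ meets $Q$. Then on $2Q$ the difference $v_Q-v_{Q'}$ solves a linear elliptic equation in divergence form whose coefficients have scale-invariant $C^2$ bounds. By \eqref{Comp}, the mean of $|v_Q-v_{Q'}|$ on $2Q$ is at most $Cm_Qr_Q$. Schauder estimates, applied to $U-v_Q=\sum\phi_{Q'}(v_{Q'}-v_Q)$, give
\[
|\nabla(U-v_Q)|+r_Q|D^2(U-v_Q)|\le Cm_Q\quad\text{on }Q.
\]
Thus $|\nabla U|\le C$ and, using \eqref{Comp} again,
\begin{equation}\label{UV}
\int_Q|\nabla U-\nabla V|\le Cm_Qr_Q^2 .
\end{equation}
Ellipticity gives $|D^2v_Q|^2\le-C\det D^2v_Q$. It follows that
\[
|D^2U|^2\le-C\det D^2U+Cm_Q^2r_Q^{-2}\quad\text{on }Q.
\]
As $\sum m_Q^2r_Q\le C$, Lemma \ref{Carl} applies on both sides of $\Gamma$ and yields
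\begin{equation}\label{SU}
\int_{D_{1/3}\setminus\Gamma}|D^2U|^2d\le C.
\end{equation}

\emph{Step 2: the test function.} Fix $\alpha>0$ and a compact set $E\subset S$ on which $\partial_eV\ge\alpha$. Let $\nu$ be the measure on $E$ given by Theorem \ref{DO}, and let $H$ be its Cauchy transform. On each side of $\Gamma$, the bounded holomorphic function $H$ is the complex gradient of a harmonic function. So Lemma \ref{Carl} gives
\begin{equation}\label{SH}
\int_{D_{1/3}\setminus\Gamma}|H'|^2d\le C.
\end{equation}
Regard $e$ as a complex number and let $h=\operatorname{Re}(eH)$, so that $\Delta h=2\pi\partial_e\nu$. Let $h_\sigma$ and $\nu_\sigma$ be radial mollifications at a small scale $\sigma$. Then $|h_\sigma|\le C$ and $|\nabla h_\sigma|\le C/\max(\sigma,d)$. Moreover $h_\sigma=h$ where $d>\sigma$.

Take $\zeta\in C_c^\infty(D_{1/3})$ equal to $1$ on $D_{3/10}$. On $\spt\nabla\zeta$ we have $|\nabla h_\sigma|\le C$. Using \eqref{Small} and the equation for $V$,
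\begin{align*}
2\pi\int\partial_eV\,d\nu_\sigma
&=\int\nabla(\zeta V)\cdot\nabla h_\sigma
=\int\nabla V\cdot\nabla(\zeta h_\sigma)+O(\delta)\\
&=\int\zeta h_\sigma\,d\mu-\int G(\nabla V)\cdot\nabla(\zeta h_\sigma)+O(\delta)\\
&=-\int\zeta\,G(\nabla V)\cdot\nabla h_\sigma+O(\delta).
\end{align*}

\emph{Step 3: the nonlinear term.} Choose $\sigma'=C\sigma$ so that $d>\sigma$ on $\Omega_{\sigma'}$ and on the corresponding region below $\Gamma$. The rest of $D_{1/3}$ has area $O(\sigma)$, so it contributes $O(\kappa)$ to the last integral. On $\Omega_{\sigma'}$ we have $h_\sigma=h$. By \eqref{UV}, replacing $\nabla V$ by $\nabla U$ there costs at most $C\sum m_Qr_Q\le C\delta$.

In the coordinates $(t,s)$ we have $H'=\partial_tH/(1+ig_t)$, and the area element is $g_s\,dt\,ds$. So $\int_{\Omega_{\sigma'}}\zeta\,G(\nabla U)\cdot\nabla h$ is the real part of a linear combination of the integrals
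\[
\iint_{s>\sigma'}\partial_tH\,B_k\,dt\,ds,\qquad B_k=\frac{\zeta\,G_k(\nabla U)\,g_s}{1+ig_t},\quad k=1,2.
\]
On the range of $\nabla U$ we have $|G|+|DG|\le C\kappa$. Hence \eqref{Planch} and \eqref{SU} give $\iint|\nabla B_k|^2s\le C\kappa^2$. By Lemma \ref{Bil} and \eqref{SH}, each of these integrals is $O(\kappa)$, uniformly in $\sigma$. The same holds below $\Gamma$. Therefore
\[
\Big|\int\partial_eV\,d\nu_\sigma\Big|\le C(\delta+\kappa).
\]

The mollifications of $V$ are $1$-Lipschitz and converge uniformly to $V$. So their derivatives along $S$ converge weak-$*$ in $L^\infty(S)$ to $\partial_eV$. As $\nu$ has bounded density, letting $\sigma\to0$ gives $\alpha\nu(E)\le C(\delta+\kappa)$. We conclude that
\[
\mathcal H^1\big(S\cap\{\partial_eV\ge\alpha\}\big)\le C(\delta+\kappa)/\alpha .
\]
Since $|\partial_eV|\le1$, the choice $\alpha=(\delta+\kappa)^{1/2}$ completes the proof.
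\end{proof}

\section{The Steep Set}\label{SteepSec}
We now pass from Lipschitz graphs to arbitrary continua.

\begin{prop}\label{Cont}
There are $\epsilon_1,C_*>0$ with the following property. Let $W$ be a supersolution with $\omega(x_0,r)\le\epsilon\le\epsilon_1$. Let $K$ be a continuum containing $x_0$ and a point outside $D_r(x_0)$. Then some $x\in K\cap D_r(x_0)$ satisfies
\[
\liminf_{s\to0}\omega(x,s)\le C_*\epsilon .
\]
\end{prop}

Up to the constants, this statement is invariant under linear changes of variable. So in proving it we assume $P=\mathrm{Id}$.

\subsection{Improving Flatness}
The proposition follows by iterating the next lemma.

\begin{lem}\label{Step}
There are $\Lambda>1$ and $\kappa_0\in(0,1)$ with the following property. Let $K$ be a continuum containing $x_0$ and a point outside $D_r(x_0)$. Let $\ell\le W$ be affine on $D_r(x_0)$, and suppose that $\epsilon>0$ satisfies
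\[
\fint_{D_r(x_0)}(W-\ell)\le\epsilon r,\qquad|\nabla\ell|+\Lambda\epsilon\le\kappa_0 .
\]
Then there is $x\in K\cap\overline D_{r/8}(x_0)$ such that one of the following holds:
\begin{enumerate}
\item[(i)] for some $s\le r/8$, we have $\beta(x,s)\le\epsilon/2$ and $|p(x,s)-\nabla\ell|\le\Lambda\epsilon$;
\item[(ii)] along a sequence $s\to0$, we have $\beta(x,s)\le\Lambda\epsilon$ and $|p(x,s)-\nabla\ell|\le\Lambda\epsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Normalize so that $x_0=0$ and $r=1$. Put $p_0=\nabla\ell$ and $\lambda=\Lambda\epsilon$. Replace $W$ by $W-\ell$ and $\A$ by $\A(p_0+\cdot)-\A(p_0)$. Then $W\ge0$ on $D_1$, and $\mu(D_{1/2})\le C\epsilon$ by \eqref{Comp}. Let $K_1$ be the component of $K\cap\overline D_{1/8}$ containing $0$. It reaches $\partial D_{1/8}$, and after a rotation it contains $(1/8,0)$.

Suppose that neither (i) nor (ii) holds at any point of $K_1$. All constants below are independent of $\Lambda$ and $\kappa_0$. We take $\Lambda$ large first, and then $\kappa_0$ small.

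\emph{Step 1: stopping.} Let $Z$ be the set of $x\in K_1$ such that $m(x,s)>C_0\epsilon$ for some $s\le1/8$. By the $5r$-covering lemma, we can fix $C_0$ so that $Z$ is covered by open disks whose radii sum to at most $1/100$.

Let $x\in K_1\setminus Z$ and $s_k=\theta^k/8$. Write $\beta_k$, $\ell_k$, $p_k$ for the quantities belonging to $D_{s_k}(x)$. For $k=0$, the flatness, the slope and $|\ell_k(x)|$ are at most $C\epsilon$. By \eqref{Dec} and \eqref{Drift}, for all $k$,
\begin{equation}\label{AllK}
\beta_k\le C_1\epsilon,\qquad|p_{k+1}-p_k|+s_k^{-1}|\ell_{k+1}(x)-\ell_k(x)|\le C_1\epsilon .
\end{equation}
Since (ii) fails, there is a first $k=k(x)$ with $|p_k|>\lambda/2$. For $\Lambda$ large we have $k\ge c\Lambda$, and $|p(x,s_i)|\le0.6\lambda$ for all $i\le k$. Since (i) fails, $\beta_k>\epsilon/2$.

Fix $n$ with $2^{-n}C_1\le1/4$, and put $s(x)=s_k$ and $R(x)=s_{k-n}$. Applying \eqref{Dec} over the last $n$ steps gives
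\[
\frac\epsilon2<\frac\epsilon4+C\,m(x,R(x)).
\]
So $\mu(D_{R(x)}(x))\ge c\epsilon R(x)$. By the $5r$-covering lemma, $K_1\setminus Z$ is covered by disks $Q_j=D_{5R_j}(x_j)$, where $R_j=R(x_j)$ and $\sum R_j\le C$. For $\Lambda$ large, each $R_j\le1/1000$.

\emph{Step 2: a Lipschitz graph.} The two families of disks together cover the continuum $K_1$. So a finite chain of distinct disks leads from $0$ to $(1/8,0)$. Join these two points by a polygonal path with one segment in each disk of the chain. Its length is at most $C$.

For $t\in[0,1/8]$, let $(t,\gamma(t))$ be the first point of the path with abscissa $t$, and let $T(t)$ be its arclength parameter. The function $T$ is increasing and bounded by $C$. By the Hardy--Littlewood inequality there is a constant $M_0$ such that, for $t$ outside a set of measure $1/100$,
\[
|\gamma(t')-\gamma(t)|\le|T(t')-T(t)|\le M_0|t'-t|\quad\text{for all }t'.
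\]
Discard also the projections of the disks covering $Z$. What remains contains a compact set $E$ with $|E|\ge1/16$. On $E$ the function $\gamma$ is $M_0$-Lipschitz, and its graph lies in $\bigcup Q_j$. Redefine $\gamma$ off $E$ so that it is $M_0$-Lipschitz on $\R$, with $\gamma'=0$ outside $[0,1/8]$.

Among the $Q_j$ that meet this graph, choose finitely many whose projections $I_j$ are disjoint and have total length at least $|E|/3$. Put $\varrho_j=s(x_j)=\theta^nR_j$. For each $j$, one of the four vectors $e=(\pm1,\pm1)/\sqrt2$ satisfies
\begin{equation}\label{Dir}
p(x_j,\varrho_j)\cdot e\ge\lambda/(2\sqrt2).
\end{equation}
Passing to a subfamily, we may assume that $e$ is the same for all $j$ and that $\sum\varrho_j\ge c$.

Let $S_j$ be the segment of length $\varrho_j/10$ centered at $x_j$ and parallel to $e$. On each $I_j$, replace the graph of $\gamma$ by the broken line that has the same endpoints and consists of $S_j$ and two connecting segments. Since $Q_j$ meets the old graph, the new graph $\Gamma$ is $M$-Lipschitz with $M=C(1+M_0)$. It contains $S=\bigcup S_j\subset D_{1/4}$.

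\emph{Step 3: truncation.} Define
\[
V(y)=\min_{z\in\overline D_1}\big(W(z)+\lambda|y-z|\big).
\]
This function is $\lambda$-Lipschitz, and $0\le V\le W$. The bound on the mean of $W$ gives $V\le C\epsilon+\lambda/100<\lambda/10$ on $D_{3/4}$. So there $V$ is the infimum of the supersolutions $W(\cdot+\xi)+\lambda|\xi|$ over $|\xi|\le1/10$. By Lemma \ref{InfLem}, $V$ is a supersolution on $D_{3/4}$.

Fix $j$, and write $x=x_j$, $s=\varrho_j$ and $k=k(x)$. We claim that $V\ge\ell_k$ on $D_{s/10}(x)$. If $s_{i+1}\le|z-x|<s_i$ with $i<k$, then $W(z)\ge\ell_i(z)$. So for $\Lambda$ large, \eqref{AllK} gives
\[
W(z)\ge\ell_k(x)-C\epsilon s_i-0.6\lambda|z-x|\ge\ell_k(x)-0.7\lambda|z-x| .
\]
The final bound also holds for $|z-x|\ge s_0$, because $W\ge0$ and $\ell_k(x)\le C\epsilon$. Hence, for $y\in D_{s/10}(x)$ and $|z-x|\ge s$,
\[
W(z)+\lambda|y-z|\ge\ell_k(x)+0.2\lambda s\ge\ell_k(y).
\]
For $|z-x|<s$, the bound $W(z)+\lambda|y-z|\ge\ell_k(y)$ follows from $W\ge\ell_k$ and $|p_k|\le\lambda$. This proves the claim.

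Thus on $D_{s/10}(x)$ the function $V-\ell_k$ is nonnegative and $2\lambda$-Lipschitz, with mean at most $C\epsilon s=C\lambda s/\Lambda$. For $\Lambda$ large it is therefore at most $\lambda s/200$ on $S_j$. By \eqref{Dir}, $V$ increases by at least $\lambda\varrho_j/40$ along $S_j$. Summing over $j$,
\[
\int_S\partial_e(V/\lambda)\,d\mathcal H^1\ge c .
\]

On the other hand, $V/\lambda$ is a $1$-Lipschitz supersolution for the field
\[
p\mapsto p+\lambda^{-1}\big(G(\nabla\ell+\lambda p)-G(\nabla\ell)\big).
\]
Since $DG(0)=0$ and $\lambda\le1$, Proposition \ref{LipProp} applies with $\delta=C/\Lambda$, $\kappa=C\kappa_0$ and uniform bounds $c_k$. It gives $c\le C(\Lambda^{-1}+\kappa_0)^{1/2}$. This is false for $\Lambda$ large and $\kappa_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Cont}]
Let $\epsilon_1=\kappa_0/(3\Lambda)$. Apply Lemma \ref{Step} with $\ell$ equal to the constant $\inf_{D_r(x_0)}W$. Whenever (i) occurs, apply it again on $D_s(x)$, with $\ell_{x,s}$ in place of $\ell$ and with $\epsilon$ halved. All the slopes that arise are at most $2\Lambda\epsilon$, so the hypotheses persist. If (ii) ever occurs, we are done by \eqref{Om}.

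Otherwise we get disks $D_{r_j}(x_j)$ with $x_j\in K$, $r_{j+1}\le r_j/8$ and $|x_{j+1}-x_j|\le r_j/8$. They satisfy $\omega(x_j,r_j)\le3\Lambda\epsilon$. The centers converge to some $x\in K$, and $D_{r_j/2}(x)\subset D_{r_j}(x_j)$. Hence $\omega(x,r_j/2)\le C\Lambda\epsilon$ for all $j$.
\end{proof}

\subsection{The Size of the Holes}
\begin{proof}[Proof of Theorem \ref{Main}]
We return to the envelope \eqref{Env} and its set $K$. Only (3) remains. The weak Harnack inequality and $W(0)\le2\epsilon$ give $\int_{D_{3/10}}W\le C\epsilon$. Let $x\in K$, $r_0=1/50$ and $r_k=\theta^kr_0$. Then
\[
\beta(x,2r_0)+\beta(x,r_0)+|p(x,r_0)|\le C\epsilon .
\]
By \eqref{Comp}, $\mu(D_{r_0}(x))\le C\epsilon$, and so $m(x,r_k)\le C\epsilon/r_k$. Induction with \eqref{Dec} and \eqref{Drift} shows that $\beta(x,r_k)+|p(x,r_k)|\le C\epsilon/r_k$, as long as the right side is at most $1$. By \eqref{Om}, there is $C_2$ with
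\[
\omega(x,r)\le C_2\epsilon/r\qquad\text{for }C_2\epsilon\le r\le r_0 .
\]
Take $r=C_3\epsilon/\tau$, where $C_3\ge C_2$ is so large that $C_2/C_3\le\epsilon_1$ and $C_*C_2/C_3<1/8$. If $r>r_0$, then (3) is trivial. If $r\le r_0$, then Proposition \ref{Cont} and \eqref{Steep} show that the component of $K$ through $x$ is contained in $D_r(x)$.
\end{proof}

\section{Filling the Holes}
On an $F$-minimal surface, the one-form $(DF(\n)\times dx)\cdot e_3$ is closed. Its integral over a closed curve is the \emph{vertical flux} of that curve. Consider a curve on a graph with $|\nabla u|\le2\tau_0$, lying over a Jordan curve $c$. With our choice of $\A$, its vertical flux equals, up to sign, the flux of $\A(\nabla u)$ across $c$.

\begin{proof}[Proof of Theorem \ref{Sheet}]
Choose $\epsilon_0$ so that the components of $K$ have diameter less than $1/8$. Then $K\cup\overline D_{1/8}\cup\partial D_{1/4}$ is a disjoint union of two compact sets, one containing $\overline D_{1/8}$ and the other $\partial D_{1/4}$. Take a smooth function equal to $0$ on the first set and $1$ on the second. Some component $c$ of an intermediate regular level set separates $\overline D_{1/8}$ from $\partial D_{1/4}$. By Theorem \ref{Main}(2), the graph $\tilde c$ of $W$ over $c$ lies in $\Sigma$, and near $\tilde c$ the surface is the graph of $W$. Let $\mathcal D$ be the planar domain bounded by $c$.

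\emph{Case (1).} Let $\Delta\subset\Sigma$ be a compact disk bounded by $\tilde c$. Near its boundary, $\Delta$ projects to the inner side of $c$. To see this, apply the maximum principle at a point of $c$ where $x_1$ is largest.

Let $L$ be either $x_3-q\cdot x'$ with $|q|\ge\tau_0$, or $-q\cdot x'$ with $q\ne0$. In the coordinates $x'$, the differential of $L|_\Sigma$ along $\tilde c$ is $\nabla W-q$ or $-q$. Since $|\nabla W|<\tau_0$ on $c$, this field is homotopic to the constant $-q$ through nowhere vanishing fields. By the Poincar\'e--Hopf theorem, the indices of the critical points of $L$ in $\Delta$ have the same sum as those of a constant field on $\mathcal D$. That sum is zero. By Theorem \ref{Index} every index is negative, so $L$ has no critical point in $\Delta$.

Hence $\Delta$ has slope less than $\tau_0$ everywhere. Its projection to the plane is an immersion that maps $\partial\Delta$ bijectively onto $c$. A degree count shows that $\Delta$ is the graph of a function $u$ on $\overline{\mathcal D}$.

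Consider the points of $\Sigma$ that lie over $\overline{\mathcal D}$ and strictly below $\Delta$. They form a compact set, because $\Sigma$ is properly embedded. None of them lies over $c$, so this set is also open in $\Sigma$. As $\Sigma$ is connected, it is empty.

\emph{Case (2).} The vertical flux of $\tilde c$ is $\pm\mu(\mathcal D)$. If it vanishes, then $W$ is a solution in $\mathcal D$, and so is smooth near $\overline{\mathcal D}$. The maximum principle for directional derivatives gives $|\nabla W|<\tau_0$ on $\mathcal D$. At a point of $K$, however, $W$ is touched from above by a function with slope $\tau_0$. So $K\cap\mathcal D=\emptyset$, and we take $u=W$.

In both cases $u$ is a positive solution on $D_{1/8}$, and $\inf_{D_\epsilon}u\le\epsilon$. The estimate on $D_{1/10}$ follows from the Harnack inequality and Theorem \ref{Reg}, after decreasing $\epsilon_0$ if necessary.
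\end{proof}

\section{Global Result}
\begin{proof}[Proof of Theorem \ref{Cone}]
Let $\delta=\epsilon_0/2$ and fix $q\in\Sigma$. For $R$ large, let $\Sigma_R$ be the component of $\Sigma\cap B_R(-\delta Re_3)$ containing $q$. These surfaces increase with $R$. Each lies above $\{x_3=-\delta R\}$ and passes within $\epsilon_0R$ of the center of its ball. So Theorem \ref{Sheet} applies after a translation and a dilation. The resulting curves $\tilde c_R$ leave every compact set as $R\to\infty$.

If $\Sigma$ is simply connected, then $\tilde c_R$ bounds a disk in $\Sigma$. By the maximum principle, this disk lies in the convex hull of $\tilde c_R$, and hence in $\Sigma_R$. If $\Sigma$ has finite genus and one end, then for $R$ large $\tilde c_R$ lies in the annular end. It is therefore null-homologous in $\Sigma$, and its flux is zero.

In either case $\Sigma_R$ contains a lowest graph $u_R$ over $D_{R/8}$, with $|\nabla u_R|<\tau_0$ and $|D^2u_R|\le C/R$ on $D_{R/10}$. The heights $u_R(0)$ are nonincreasing in $R$, and they are positive because $\Sigma$ misses the cone. So a subsequence of the $u_R$ converges locally uniformly to an affine function. Its graph is contained in the closed, connected, embedded surface $\Sigma$, and therefore equals $\Sigma$.
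\end{proof}

\appendix
\section{Results from Elliptic Theory and Harmonic Analysis}\label{App}

\subsection{Linear Equations}
We freely use the maximum principle, the Harnack and weak Harnack inequalities, and the De Giorgi and Schauder estimates \cite{GT}. The next statement is due to Stampacchia \cite{St}.

\begin{thm}\label{Lin}
Let $b$ be a bounded, measurable, uniformly elliptic matrix field on $D_r$, not necessarily symmetric. Let $w\in H_0^1(D_r)$ solve $-\Div(b\nabla w)=\mu$, where $\mu\ge0$ is a finite measure. Then
\[
c\,\mu(D_{r/2})\le\fint_{D_r}w\le C\mu(D_r),\qquad r\fint_{D_r}|\nabla w|\le C\mu(D_r).
\]
\end{thm}
For the bounds on the mean, test with the solution $\psi\in H_0^1(D_r)$ of $-\Div(b^T\nabla\psi)=1$. It satisfies $0\le\psi\le Cr^2$, and $\psi\ge cr^2$ on $D_{r/2}$.

\subsection{Quasilinear Equations}
Let $\A$ be smooth, with $D\A$ uniformly elliptic and all derivatives of positive order bounded. The Dirichlet problem for $\Div\A(\nabla v)=0$ has a unique solution in $H^1$, and the comparison principle holds. Differences of solutions, and derivatives of solutions, solve linear uniformly elliptic equations. The linear theory therefore gives the following; see \cite[Chapters 8 and 13]{GT}.

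\begin{thm}\label{Reg}
Let $v$ be a solution on $D_r$ and let $\ell\le v$ be affine. Suppose $\fint_{D_r}(v-\ell)\le\beta r$, where $\beta\le\beta_0$. Then $v$ is smooth, and $r^{k-1}|D^k(v-\ell)|\le C\beta$ on $D_{r/2}$ for each $k\ge0$. The constant depends only on $k$, $\beta_0$ and the bounds on $\A$.
\end{thm}

\begin{lem}\label{InfLem}
The infimum of an equi-Lipschitz family of supersolutions that is bounded below is a supersolution.
\end{lem}
\begin{proof}
The minimum of two supersolutions of a monotone equation is a supersolution. So the infimum $W$ is a locally uniform limit of equi-Lipschitz supersolutions $W_n$, whose measures are locally bounded. Test the equation for $W_n$ with $\phi(W_n-W)$, where $\phi$ is a cutoff. This shows that $\nabla W_n\to\nabla W$ in $L^2_{\mathrm{loc}}$, so the inequality passes to the limit.
\end{proof}

\subsection{Critical Points}
Writing $\Sigma$ as a graph over its tangent plane and applying the theorem of Hartman and Wintner \cite{HW} gives the following.

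\begin{thm}\label{Index}
Let $\Sigma$ be connected and $a$-minimal, and let $L$ be a linear function that is not constant on $\Sigma$. Then the critical points of $L|_\Sigma$ are isolated, and at each of them the gradient has negative index. In particular $L|_\Sigma$ has no local extremum.
\end{thm}

\subsection{Bounded Cauchy Transforms}
The last result combines the theorem of Coifman, McIntosh and Meyer \cite{CMM} with the duality argument of Davie and \O ksendal \cite{DO}. See \cite[Chapter VII]{Ch} or \cite[Chapter 4]{To}.

\begin{thm}\label{DO}
Let $E$ be a compact subset of an $M$-Lipschitz graph. There is a measure $\nu$ with $0\le\nu\le\mathcal H^1|_E$ and $\nu(E)\ge c\,\mathcal H^1(E)$, such that
\[
H(z)=\int\frac{d\nu(w)}{z-w}
\]
satisfies $|H|\le C$ on $\mathbb C\setminus E$. Here $c,C>0$ depend only on $M$.
\end{thm}

\end{document}
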